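\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb{R}}}
\newcommand\bbE{{\mathbb{E}}}
\newcommand\bbP{{\mathbb{P}}}
\newcommand\bbD{{\mathbb{D}}}
\newcommand\bbK{{\mathbb{K}}}
\newcommand\calF{{\mathcal{F}}}
\newcommand\sL{{\mathcal{L}}}
\newcommand\rd{{\mathrm{d}}}
\newcommand\e{{\mathrm{e}}}
\newcommand\im{{\mathrm{i}}}
\newcommand\id{{\mathbf{1}}}
\newcommand\KR{{\mathrm{KR}}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Uniqueness and Non-uniqueness of Stable Processes with Critical Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a rotationally symmetric $\alpha$-stable process on $\R^d$ with $\alpha\in(1,2)$. We find all exponents $q>1$ for which smallness of the scaling-invariant weak Morrey norm of $b$ forces $\rd X_t=\rd Y_t+b(X_t)\rd t$ to have a unique weak solution. They are the exponents $q>(d-1)/(\alpha-1)$. In this range uniqueness holds among all weak solutions, with no occupation time estimate assumed, and an arbitrary Kato class drift may be added to $b$. In particular, every $b\in L^{d/(\alpha-1)}(\R^d)$ is allowed. For $d\geq2$ and $q=(d-1)/(\alpha-1)$, we construct a divergence-free drift of arbitrarily small norm for which uniqueness in law fails from every starting point.
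\end{abstract}

\section{Introduction}\label{S:1}

We fix $d\geq1$ and $\alpha\in(1,2)$, and put $\beta:=\alpha-1$. Let $Y$ be a rotationally symmetric $\alpha$-stable process in $\R^d$, normalized by $Y_0=0$ and $\bbE[\e^{\im\xi\cdot Y_t}]=\e^{-t|\xi|^\alpha}$. Its generator is $-\Lambda$, where $\Lambda:=(-\Delta)^{\alpha/2}$. We write $B(x,r)$ for the open ball with center $x$ and radius $r$, and $|E|$ for the Lebesgue measure of $E$.

\begin{defn}
For a measurable function $f$ on $\R^d$, $q\geq1$ and $r\in(0,\infty]$, set
\begin{align*}
M_f(r)&:=\sup_{x\in\R^d}\int_{B(x,r)}\frac{|f(y)|}{|x-y|^{d-\beta}}\,\rd y,\\
\|f\|_{q,r}&:=\sup_{x\in\R^d,\ 0<\rho\leq r}\rho^{\beta-d/q}\,\|f\|_{L^q(B(x,\rho))},\\
\|f\|^*_{q,r}&:=\sup_{x\in\R^d,\ 0<\rho\leq r}\ \sup_{t>0}\ \rho^{\beta-d/q}\,t\,\big|\{y\in B(x,\rho):|f(y)|>t\}\big|^{1/q}.
\end{align*}
The \emph{Kato class} $\bbK_{d,\alpha-1}$ consists of those $f$ with $M_f(r)\to0$ as $r\downarrow0$. We call $\|f\|_{q,r}$ the \emph{Morrey norm} of $f$ and $\|f\|^*_{q,r}$ its \emph{weak Morrey norm}.
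\end{defn}

The two norms are related by
\begin{equation}\label{e:1.1}
\|f\|^*_{q,r}\leq\|f\|_{q,r}\qquad\text{and}\qquad \|f\|_{q',r}\leq C(d,q,q')\,\|f\|^*_{q,r}\quad\text{for }1\leq q'<q.
\end{equation}

Given a Borel vector field $b$ on $\R^d$, we study the stochastic differential equation (SDE)
\begin{equation}\label{e:1.2}
\rd X_t=\rd Y_t+b(X_t)\,\rd t .
\end{equation}
A \emph{weak solution} is a pair $(X,Y)$ of adapted c\`adl\`ag processes on a filtered probability space such that $Y$ is a stable process with respect to the filtration and, almost surely,
\[
\int_0^t|b(X_s)|\,\rd s<\infty\quad\text{and}\quad X_t=X_0+Y_t+\int_0^tb(X_s)\,\rd s\qquad\text{for all }t\geq 0 .
\]
Nothing else is required of $X$. Put $\sL^b:=-\Lambda+b\cdot\nabla$. A probability measure on the Skorokhod space $\bbD:=\bbD([0,\infty);\R^d)$ solves the \emph{martingale problem} for $(\sL^b,C_c^\infty(\R^d))$ with initial value $x$ if the coordinate process $X$ starts at $x$ and, for each $f\in C_c^\infty(\R^d)$, the integrals $\int_0^t|\sL^bf(X_s)|\rd s$ are a.s.\ finite and $f(X_t)-f(X_0)-\int_0^t\sL^bf(X_s)\rd s$ is a martingale.

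Chen and Wang \cite[Theorem 1.2]{CW} proved that \eqref{e:1.2} and the martingale problem are well posed when $|b|\in\bbK_{d,\alpha-1}$. Our first result adds a scaling-critical term to such a drift. Their theorem is the case $b^{(2)}=0$.

\begin{thm}\label{T:1.2}
Let $q>1$ and $q>(d-1)/(\alpha-1)$. There is $\eps_0=\eps_0(d,\alpha,q)>0$ with the following property. Suppose that $b=b^{(1)}+b^{(2)}$, where
\[
|b^{(1)}|\in\bbK_{d,\alpha-1}\qquad\text{and}\qquad\|b^{(2)}\|^*_{q,r}\leq\eps_0\ \text{ for some }r>0 .
\]
Then for every $x\in\R^d$, SDE \eqref{e:1.2} has a weak solution with $X_0=x$, and all such solutions have the same law $\bbP_x$. This law is the only solution to the martingale problem for $(\sL^b,C_c^\infty(\R^d))$ with initial value $x$. The family $\{\bbP_x\}$ is strong Markov, and the process $X_t-X_0-\int_0^tb(X_s)\rd s$ on $\bbD$ is rotationally symmetric $\alpha$-stable under every $\bbP_x$.
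\end{thm}

Take $q=d/\beta$. Then $\|f\|^*_{q,r}$ is at most the weak $L^q$ norm of $f$, and it tends to $0$ with $r$ if $f\in L^q(\R^d)$. This gives the following.

\begin{cor}\label{C:1.3}
The conclusions of Theorem \ref{T:1.2} hold for every $b\in \bbK_{d,\alpha-1}+L^{d/(\alpha-1)}(\R^d)$. They also hold if $b$ has small enough norm in weak $L^{d/(\alpha-1)}$, for instance if $|b(x)|\leq c|x|^{1-\alpha}$ with $c$ small.
\end{cor}

Our second result shows that the range of $q$ in Theorem \ref{T:1.2} cannot be enlarged. The \emph{resolvent measure} of a process $X$ is the probability measure $E\mapsto\bbE\int_0^\infty\e^{-t}\id_E(X_t)\,\rd t$.

\begin{thm}\label{T:1.4}
Let $d\geq2$ and $q_*:=(d-1)/(\alpha-1)$. For every $\eps>0$ there is a divergence-free $b\in L^1(\R^d;\R^d)$ with $\|b\|^*_{q_*,\infty}\leq\eps$ and the following property. For every $x\in\R^d$, the resolvent measures of the weak solutions to \eqref{e:1.2} with $X_0=x$ are dense, in total variation, in the set of all absolutely continuous probability measures on $\R^d$. In particular, neither \eqref{e:1.2} nor the martingale problem is well posed from any starting point.
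\end{thm}

In view of \eqref{e:1.1}, the two theorems give a dichotomy for all $d\geq1$ and $q>1$: \emph{smallness of $\|b\|^*_{q,\infty}$ guarantees uniqueness in law if and only if $q>(d-1)/(\alpha-1)$.} For the Morrey norm $\|b\|_{q,\infty}$ they decide every $q>1$ except $q=q_*$, which we leave open. Some smallness is necessary in Theorem \ref{T:1.2}, because a large attracting multiple of $x|x|^{-\alpha}$ admits no weak solution from the origin \cite[Example 1]{KY}. We do not determine the best $\eps_0$.

\medskip

Drifts in $L^p+L^\infty$ with $p>d/\beta$ were treated by Podolynny and Portenko \cite{PP}. The Kato class was reached in \cite{CW} and, for measures, by Kim and Song \cite{KS}, building on the heat kernel estimates of Bogdan and Jakubowski \cite{BJ}. The works closest to ours are \cite{KM} and \cite{KY}. For $d\geq3$, Kinzebulatov and Madou \cite{KM} constructed weak solutions for weakly form-bounded drifts with small form-bound. This class contains the Kato class and the drifts with small $\|b\|_{q,\infty}$ for some $q>1/\beta$. They proved uniqueness only among families of solutions with additional regularity, and left uniqueness in law open. Kinzebulatov and Yue \cite{KY} treated the latter Morrey drifts for $d\geq2$, allowing time dependence, and proved uniqueness among solutions that satisfy an occupation time estimate.

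Theorem \ref{T:1.2} removes these side conditions for time-independent drifts with $q>(d-1)/\beta$. When $d=2$, this is the whole range of exponents in \cite{KY}. When $d\geq3$, the drift of Theorem \ref{T:1.4} satisfies the hypotheses of both papers, so their uniqueness statements cannot be made unconditional. To our knowledge, uniqueness among all weak solutions was not known even for $b\in L^{d/\beta}$.

\medskip

The uniqueness proof in \cite{CW} uses the boundedness of the gradient of the resolvent, which fails for critical drifts. We use instead an occupation time inequality that holds for a stable process plus \emph{any} adapted continuous process of finite variation (Theorem \ref{T:2.1} and Lemma \ref{L:3.2}). Its proof follows the scheme of Stolyarov \cite{St}, in which a vector measure is smoothed at successive scales and each location is classified as ``flat'' or ``convex''. That scheme was designed for measures obeying a linear constraint. Here the constraint is the positivity of the occupation measure, and the new ingredient is an energy estimate that exploits it (Lemma \ref{L:2.2}). The condition on $q$ says that the dimension $d-q\beta$ of the singularities is less than one. The same threshold appears in the trace inequality of Rai\c{t}\u{a}, Spector and Stolyarov \cite{RSS} for divergence-free measures.

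Theorem \ref{T:1.4} is proved by convex integration. Concentration on thin tubes goes back, for transport equations, to Modena and Sz\'ekelyhidi \cite{MS}. The passage from positive solutions to non-uniqueness of paths is as in Bru\'e, Colombo and De Lellis \cite{BCD}. L\"u and R\"ockner \cite{LR} obtained non-uniqueness in law in this way for Brownian noise and supercritical drifts. For a small critical drift, the error caused by the noise is larger than the flux produced by the drift. The iteration still converges, because this error is orthogonal to the tube and therefore costs only a second order term.

Section \ref{S:2} contains the occupation measure estimate. Theorem \ref{T:1.2} is proved in Section \ref{S:3} and Theorem \ref{T:1.4} in Section \ref{S:4}. The letters $c$ and $C$ denote positive constants depending only on $d$, $\alpha$ and $q$. Further dependence is shown by subscripts.

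\section{Occupation measure estimate}\label{S:2}

Let $p_t$ be the density of $Y_t$ and $P_tf:=p_t*f$. We recall (see \cite{BJ}) that
\begin{equation}\label{e:2.1}
p_t(x)\asymp\frac{t}{(t^{1/\alpha}+|x|)^{d+\alpha}},\qquad|\nabla p_t(x)|\leq\frac{C\,p_t(x)}{t^{1/\alpha}+|x|}.
\end{equation}
Thus $p_t(x)\asymp p_{t'}(x')$ when $t\asymp t'$ and $|x-x'|\leq Ct^{1/\alpha}$. Scaling gives $|\partial_tp_t|\leq Cp_t/t$, and the semigroup property gives $|\nabla^kp_t|\leq C_kt^{-k/\alpha}p_t$. Moreover $\int_0^1|\nabla p_t(x)|\rd t\leq C(|x|^{\beta-d}\wedge|x|^{-d-1-\alpha})$, so by scaling
\begin{equation}\label{e:2.2}
\sup_{x}\int_0^{r^\alpha}\big(|\nabla p_t|*V\big)(x)\,\rd t\leq CM_V(r)\qquad\text{for }V\geq0 .
\end{equation}
We fix a radial smooth probability density $\varphi$ supported in $B(0,1)$ and put $\varphi_\eps:=\eps^{-d}\varphi(\cdot/\eps)$. The total variation of a measure is denoted by $\|\cdot\|$.

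\begin{thm}\label{T:2.1}
Let $q>1$ and $q\beta>d-1$. Let $u$ be a finite positive measure and $w$ a finite $\R^d$-valued measure such that $\Lambda u+\dv w=0$, that is,
\begin{equation}\label{e:2.3}
\int\Lambda f\,\rd u=\int\nabla f\cdot\rd w\qquad\text{for every }f\in C_c^\infty(\R^d).
\end{equation}
Then $u$ is absolutely continuous, and for all Borel $V\geq0$ and $r>0$,
\[
\int V\,\rd u\leq C\,\min\big\{M_V(r),\|V\|_{q,r}\big\}\,\big(r^{-\beta}\|u\|+\|w\|\big).
\]
\end{thm}

The Morrey bound is the new part. Fix $\gamma$ with
\begin{equation}\label{e:2.4}
0\vee(d-q\beta)<\gamma<1\wedge(d-\beta).
\end{equation}
This is possible by the assumptions on $q$. The next lemma says that if $w$ has an almost constant direction, then it is at least $\gamma$-dimensional. For a function $f$ we write $f(Q):=\int_Qf\,\rd x$.

\begin{lemma}\label{L:2.2}
Let $\lambda\in(0,1/4]$, and let $\mathcal Q$ be the family of cubes of a grid, each of diameter $\lambda$, that meet $B(0,1)$. Let $u\geq0$ and $w$ be integrable functions satisfying \eqref{e:2.3}. Put $\nu:=|w|$, $\bar p:=p_{1-\lambda^\alpha}$, $m:=\int\bar p\,\nu$ and $U:=\int\bar p\,u$. If $|\int\bar p\,w|\geq(1-\lambda^{2\gamma})m$, then
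\[
\sum_{Q\in\mathcal Q}\nu(Q)\big(\nu(Q)+\lambda^{-\beta}u(Q)\big)\leq C\lambda^\gamma\,m\,(m+U),
\]
where $C$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Note that $\bar p\asymp p_1$ uniformly in $\lambda$. Let $e$ be the unit vector in the direction of $\int\bar p\,w$. Since $|w-\nu e|^2=2\nu(\nu-e\cdot w)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:2.5}
\int\bar p\,|w-\nu e|\leq\sqrt2\,\lambda^\gamma m .
\end{equation}

Let $H_1(z):=-(e\cdot z)|z|^{-\gamma}$ and $H_2(z):=-|z|^{1-\gamma}$. The distributions $\Lambda H_i$ are smooth off the origin and homogeneous of degree $-\gamma-\beta>-d$. Hence they are locally integrable functions bounded by $C|z|^{-\gamma-\beta}$. The classical formula
\[
\Lambda|z|^{\sigma}=2^\alpha\,\frac{\Gamma(\frac{d+\sigma}2)\,\Gamma(\frac{\alpha-\sigma}2)}{\Gamma(\frac{d+\sigma-\alpha}2)\,\Gamma(-\frac\sigma2)}\,|z|^{\sigma-\alpha},\qquad 0\vee(\alpha-d)<\sigma<1,
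\]
with $\sigma=1-\gamma$ shows that $\Lambda H_2=c|z|^{-\gamma-\beta}$ with $c>0$. So we can fix $K=K(d,\alpha,\gamma)$ such that $\Lambda(H_1+KH_2)\geq|z|^{-\gamma-\beta}$. Direct differentiation gives $\partial_eH_1\leq-(1-\gamma)|z|^{-\gamma}$.

Let $\zeta$ be a smooth radial function with $0\leq\zeta\leq1$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. Define $\Phi_i:=\zeta\,(\varphi_\lambda*H_i)$ and $\Phi:=\Phi_1+K\Phi_2$. Then $|\nabla\Phi_i(z)|\leq C(\lambda+|z|)^{-\gamma}\id_{B(0,3)}(z)$, and
\begin{equation}\label{e:2.6}
\Lambda\Phi\geq c\lambda^{-\gamma-\beta}\id_{B(0,\lambda)}-Cp_1,\qquad
\partial_e\Phi_1\leq-c\lambda^{-\gamma}\id_{B(0,\lambda)}+C\id_{B(0,3)} .
\end{equation}
To see the first bound, note that on $B(0,1)$ the cut-off changes $\Lambda(\varphi_\lambda*H_i)$ by a bounded amount. Outside $B(0,1)$ we have $|\Lambda\Phi(z)|\leq C|z|^{-d-\alpha}$, because $\Phi$ is bounded, supported in $B(0,3)$, and bounded in $C^2$ on $\{|z|\geq1/2\}$, all uniformly in $\lambda$.

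Apply \eqref{e:2.3} to $f=\Phi*(\zeta\nu)$:
\begin{equation}\label{e:2.7}
\iint\Lambda\Phi(x-y)\,u(x)\,\zeta(y)\nu(y)\,\rd x\,\rd y=\iint\nabla\Phi(x-y)\cdot w(x)\,\zeta(y)\nu(y)\,\rd x\,\rd y .
\end{equation}
Since $u\geq0$, \eqref{e:2.6} shows that the left side is at least $c\lambda^{-\gamma-\beta}\sum_Qu(Q)\nu(Q)-CmU$. On the right side, replacing $w$ by $\nu e$ causes an error of at most $Cm^2$, by \eqref{e:2.5}. After this replacement, $\Phi_1$ contributes at most $-c\lambda^{-\gamma}\sum_Q\nu(Q)^2+Cm^2$. Since $\partial_e\Phi_2$ is odd, the contribution of $\Phi_2$ equals
\[
\frac K2\iint\partial_e\Phi_2(x-y)\,\big(\zeta(y)-\zeta(x)\big)\,\nu(x)\nu(y)\,\rd x\,\rd y .
\]
The kernel here is bounded by $C$ and vanishes outside $B(0,6)\times B(0,6)$, so this term is at most $Cm^2$. Inserting these bounds in \eqref{e:2.7} proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T:2.1}.} By scaling we may take $r=1$. There are four steps.

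\medskip

(i) A cut-off argument extends \eqref{e:2.3} to smooth functions that are bounded together with their derivatives. In particular,
\begin{equation}\label{e:2.8}
\partial_tP_tu=-\Lambda P_tu=\dv P_tw .
\end{equation}
The $L^1$ norm of the right side is at most $Ct^{-1/\alpha}\|w\|$, which is integrable at $t=0$. So $P_tu$ converges in $L^1$ as $t\downarrow0$, the measure $u$ has a density, and $u\leq P_1u+\int_0^1|\nabla p_t|*|w|\,\rd t$. As $P_1V\leq CM_V(1)$, the Kato bound follows from \eqref{e:2.2}.

\medskip

(ii) From now on assume $\|V\|_{q,1}\leq1$. Let $\lambda\in(0,1/4]$ be a small number, to be fixed in step (iii). Put $a:=1/(2q)$, and for $k\geq0$ define $r_k:=\lambda^k$, $t_k:=r_k^\alpha$ and
\begin{gather*}
u_k:=P_{t_k}u,\qquad w_k:=P_{t_k}w,\qquad\vartheta_k:=r_k^{q\beta}P_{t_k}(V^q),\\
F_k:=|w_k|^{1-a}\Big[\vartheta_k\big(|w_k|+r_k^{-\beta}u_k\big)\Big]^a,\qquad
S_k:=\int F_k\,\rd x,\qquad D_k:=\int\vartheta_k\,r_k^{-\beta}u_k\,\rd x .
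\end{gather*}
Covering $\R^d$ by balls of radius $r_k$ shows that $\vartheta_k\leq C$. Hence $S_k$ and $D_k$ are finite, $S_0\leq C(\|u\|+\|w\|)$, and
\begin{equation}\label{e:2.9}
\big(\vartheta_k^{1/q}+\vartheta_k\big)|w_k|\leq CF_k .
\end{equation}
For $t\in[2t_j,2t_{j-1}]$ we have $|\dv P_tw|=|\dv P_{t-t_j}w_j|\leq C_\lambda r_j^{-1}P_{t_j}|w_j|$. Integrating \eqref{e:2.8}, we get
\begin{equation}\label{e:2.10}
P_{2t_k}u\leq P_2u+C_\lambda\sum_{j=1}^kr_j^\beta\,P_{t_j}|w_j| .
\end{equation}
Integrate \eqref{e:2.10} against $V$ and let $k\to\infty$. Since $r_j^\beta P_{t_j}V\leq\vartheta_j^{1/q}$ by Jensen's inequality, Fatou's lemma and \eqref{e:2.9} give
\begin{equation}\label{e:2.11}
\int V\,\rd u\leq C\|u\|+C_\lambda\sum_{j\geq1}S_j .
\end{equation}
Next, integrate \eqref{e:2.10} against $r_k^{(q-1)\beta}V^q$ to obtain
\[
D_k\leq Cr_k^{(q-1)\beta}\|u\|+C_\lambda\sum_{j=1}^k(r_k/r_j)^{(q-1)\beta}\int\vartheta_j|w_j|\,\rd x .
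\]
Since $q>1$, summing over $k$ and using \eqref{e:2.9} yields, for every $N$,
\begin{equation}\label{e:2.12}
\sum_{k=0}^ND_k\leq C_\lambda\Big(\|u\|+\sum_{j=1}^NS_j\Big).
\end{equation}

\medskip

(iii) Define $E_k:=P_{t_k-t_{k+1}}|w_{k+1}|-|w_k|$. Then $E_k\geq0$ and $\int E_k=\|w_{k+1}\|_1-\|w_k\|_1$, so
\begin{equation}\label{e:2.13}
\sum_{k\geq0}\int E_k\,\rd x\leq\|w\| .
\end{equation}
We claim that $\lambda=\lambda(d,\alpha,q)$ can be chosen so that for all $\eps>0$, $k\geq0$ and $x\in\R^d$,
\begin{equation}\label{e:2.14}
\frac1{|B(x,r_k)|}\int_{B(x,r_k)}F_{k+1}\,\rd y\leq\frac12F_k(x)+\eps\,\vartheta_k(x)\,r_k^{-\beta}u_k(x)+C_{\lambda,\eps}E_k(x).
\end{equation}
Replacing $u$, $w$, $V$ by $r_k^{-\beta}u(x+r_k\cdot)$, $w(x+r_k\cdot)$, $r_k^\beta V(x+r_k\cdot)$, we may assume $k=0$ and $x=0$. We use the notation of Lemma \ref{L:2.2} for the pair $(u_1,w_1)$, which satisfies \eqref{e:2.3}. Thus $\nu=|w_1|$, $U=u_0(0)$, $\int\bar p\,w_1=w_0(0)$ and $E_0(0)=m-|w_0(0)|$. Write $\vartheta:=\vartheta_0(0)$.

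Suppose first that $E_0(0)>\lambda^{2\gamma}m$. We have $\vartheta_1\leq C_\lambda\vartheta$ on $B(0,1)$. By the inequalities of H\"older and Young,
\[
\frac1{|B(0,1)|}\int_{B(0,1)}F_1\,\rd y\leq C_\lambda\,m^{1-a}\big[\vartheta(m+U)\big]^a\leq\eps\,\vartheta U+C_{\lambda,\eps}\,m .
\]
Since $m\leq\lambda^{-2\gamma}E_0(0)$, this gives \eqref{e:2.14}.

Suppose now that $E_0(0)\leq\lambda^{2\gamma}m$, so that Lemma \ref{L:2.2} applies. Let $\vartheta_Q:=\sup_Q\vartheta_1$. By \eqref{e:2.1}, $\vartheta_1$ is comparable to $\vartheta_Q$ on $Q$. Therefore
\[
\sum_{Q\in\mathcal Q}\vartheta_Q\leq C\lambda^{-d}\int\bar p\,\vartheta_1=C\lambda^{q\beta-d}\,\vartheta .
\]
Apply H\"older's inequality on each cube, and then to the sum with exponents $1/(1-2a)$, $1/a$, $1/a$:
\begin{align*}
\int_{B(0,1)}F_1\,\rd y
&\leq\sum_{Q\in\mathcal Q}\nu(Q)^{1-2a}\,\vartheta_Q^a\,\Big[\nu(Q)\big(\nu(Q)+\lambda^{-\beta}u_1(Q)\big)\Big]^a\\
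&\leq C\,m^{1-2a}\big(\lambda^{q\beta-d}\vartheta\big)^a\big(\lambda^\gamma m(m+U)\big)^a
=C\lambda^{a(\gamma+q\beta-d)}\,m^{1-a}\big[\vartheta(m+U)\big]^a .
\end{align*}
If $\lambda^{2\gamma}\leq1/2$, then $m\leq2|w_0(0)|$, and the right side is at most $C\lambda^{a(\gamma+q\beta-d)}F_0(0)$. Here $C$ is independent of $\lambda$, and the exponent is positive by \eqref{e:2.4}. So \eqref{e:2.14} holds for small $\lambda$. We fix such a $\lambda$.

\medskip

(iv) Integrate \eqref{e:2.14} in $x$ and sum over $0\leq k<N$. By \eqref{e:2.12} and \eqref{e:2.13},
\[
\sum_{k=1}^NS_k\leq\frac12S_0+\Big(\frac12+\eps C_\lambda\Big)\sum_{k=1}^NS_k+\eps C_\lambda\|u\|+C_{\lambda,\eps}\|w\| .
\]
Taking $\eps=1/(4C_\lambda)$ gives $\sum_kS_k\leq C(\|u\|+\|w\|)$. The theorem now follows from \eqref{e:2.11}. \qed

\section{Existence and uniqueness}\label{S:3}

We begin with three lemmas that require no smallness of $b$. Filtrations are augmented to satisfy the usual conditions.

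\begin{lemma}\label{L:3.1}
For any Borel $b$, the solutions to the martingale problem for $(\sL^b,C_c^\infty(\R^d))$ are exactly the laws of the weak solutions to \eqref{e:1.2}. Under each of them, $X_t-X_0-\int_0^tb(X_s)\rd s$ is a rotationally symmetric $\alpha$-stable process.
\end{lemma}

\begin{proof}
By It\^o's formula, the law of a weak solution solves the martingale problem. Conversely, take a solution to the martingale problem. Test functions that agree with the coordinates on large balls show that $\int_0^t|b(X_s)|\rd s<\infty$ a.s. Let $f(x)=\e^{\im\xi\cdot x}$ and $f_R=f\zeta(\cdot/R)$, with $\zeta$ as in Lemma \ref{L:2.2}. Then $f_R$, $\nabla f_R$, $\Lambda f_R$ converge boundedly to $f$, $\nabla f$, $\Lambda f$. Stopping when $\int_0^t|b(X_s)|\rd s$ reaches $n$, we see that $f(X_t)-\int_0^t\sL^bf(X_s)\rd s$ is a local martingale. Put $Y_t:=X_t-X_0-\int_0^tb(X_s)\rd s$. Integration by parts shows that $\exp(\im\xi\cdot Y_t+t|\xi|^\alpha)$ is a local martingale. It is bounded on bounded time intervals, hence a martingale. So $Y$ is a stable process for the given filtration.
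\end{proof}

\begin{lemma}\label{L:3.2}
Let $X_t=X_0+Y_t+A_t$ be adapted, where $Y$ is a stable process for the filtration and $A$ is continuous with finite total variation $|A|_t$. Let $q$ be as in Theorem \ref{T:2.1}. For all $r>0$, Borel $V\geq0$ and stopping times $\tau\leq r^\alpha$ with $\bbE|A|_\tau<\infty$,
\[
\bbE\int_0^\tau V(X_t)\,\rd t\leq C\,\min\big\{M_V(r),\|V\|_{q,r}\big\}\,\big(r+\bbE|A|_\tau\big).
\]
In particular, $X$ a.s.\ spends no time in any given Lebesgue null set.
\end{lemma}

\begin{proof}
Define the measures $u$ and $w$ by $\int f\,\rd u=\bbE\int_0^\tau f(X_t)\rd t$ and
\[
\int h\cdot\rd w=\bbE\int_0^\tau h(X_t)\cdot\rd A_t+\bbE\int_0^1h\big(X_\tau+s(X_0-X_\tau)\big)\cdot(X_0-X_\tau)\,\rd s .
\]
For $h=\nabla f$ the last term equals $\bbE[f(X_0)-f(X_\tau)]$, so It\^o's formula gives \eqref{e:2.3}. We have $\|u\|\leq r^\alpha$. Since $\bbE\sup_{t\leq r^\alpha}|Y_t|\leq Cr$, we also have $\|w\|\leq2\bbE|A|_\tau+Cr$. Now apply Theorem \ref{T:2.1}. The last assertion follows by localization.
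\end{proof}

\begin{lemma}\label{L:3.3}
Let $X^n$ be weak solutions with bounded continuous drifts $g_n$ and resolvent measures $\mu_n$, and suppose that $X_0^n\to x$ in law. Assume that there are bounded continuous $h_m$ such that $h_m\to b$ a.e.\ and
\[
\eps_m:=\limsup_{n\to\infty}\int|g_n-h_m|\,\rd\mu_n\longrightarrow0 .
\]
Then a subsequence of $X^n$ converges in law to a weak solution of \eqref{e:1.2} started at $x$.
\end{lemma}

\begin{proof}
Write $X^n=X_0^n+Y^n+A^n$. For every $T$,
\[
\limsup_{n\to\infty}\ \bbE\sup_{t\leq T}\Big|A_t^n-\int_0^th_m(X_s^n)\,\rd s\Big|\leq\e^T\eps_m .
\]
The integrals are Lipschitz in $t$, uniformly in $n$, so $\{A^n\}$ is tight in $C([0,\infty);\R^d)$. Along a subsequence, $(X^n,Y^n,A^n)$ converges in law to $(X,Y,A)$ with $X=x+Y+A$. Independence of the future increments of $Y^n$ from the past of $(Y^n,A^n)$ is preserved in the limit. Thus $Y$ is a stable process for the filtration generated by $(Y,A)$. By continuity of $h_m$ and Fatou's lemma,
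\[
\bbE\sup_{t\leq T}\Big|A_t-\int_0^th_m(X_s)\rd s\Big|\leq\e^T\eps_m,\qquad
\bbE\int_0^\infty\e^{-t}|h_m-h_k|(X_t)\,\rd t\leq\eps_m+\eps_k .
\]
So $h_m(X_t)$ converges in $L^1(\e^{-t}\rd t\otimes\bbP)$ to a process $a_t$, and $A_t=\int_0^ta_s\rd s$. By Lemma \ref{L:3.2}, $X$ spends no time in the set where $h_m$ does not converge to $b$. Hence $a_t=b(X_t)$ a.e.
\end{proof}

For the rest of this section $q$ is as in Theorem \ref{T:2.1}, and $\delta\in(0,1)$ is a small constant depending only on $d$, $\alpha$ and $q$. We decrease $\delta$ finitely many times below. Put
\[
N(f):=\inf\big\{M_{f_1}(1)+\|f_2\|_{q,1}:\ f=f_1+f_2\big\},\qquad\theta:=\frac{q-1}{q+1}.
\]
Let $\mathcal S$ be the class of all weak solutions, with any initial law, whose drift $g$ satisfies $N(g)\leq\delta$. If $X\in\mathcal S$, $\sigma$ is a finite stopping time and $G\in\calF_\sigma$ has positive probability, then $X_{\sigma+\cdot}$ under $\bbP(\cdot\,|\,G)$ is again in $\mathcal S$.

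\begin{lemma}\label{L:3.4}
Let $X\in\mathcal S$.

{\rm(i)} For every finite stopping time $\sigma$, every $r\leq1$ and every Borel $f$,
\[
\bbE\Big[\int_\sigma^{\sigma+r^\alpha}|f(X_t)|\,\rd t\,\Big|\,\calF_\sigma\Big]\leq CN(f)\,r,\qquad
\bbE\Big[\sup_{t\leq r^\alpha}|X_{\sigma+t}-X_\sigma|\,\Big|\,\calF_\sigma\Big]\leq Cr .
\]

{\rm(ii)} For $0<t_0<T$, the measure $u(E):=\bbE\int_{t_0}^T\id_E(X_t)\rd t$ has a density whose norm in $L^{1/\theta}(\R^d)$ is at most $C_{t_0,T}$.
\end{lemma}

\begin{proof}
Let $g$ be the drift of $X$ and $A_t=\int_0^tg(X_s)\rd s$.

(i) We may take $\sigma=0$ and estimate unconditional expectations. Let $\tau:=r^\alpha\wedge\inf\{t:|A|_t\geq n\}$. Lemma \ref{L:3.2} gives $\bbE|A|_\tau\leq C\delta(r+\bbE|A|_\tau)$. If $C\delta\leq1/2$, we can absorb the last term and let $n\to\infty$ to get $\bbE|A|_{r^\alpha}\leq C\delta r$. This gives the second bound. The first follows from another application of Lemma \ref{L:3.2}.

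(ii) Define $n(t,h):=\sup_y\bbE\,p_h(X_t-y)$, which is at most $Ch^{-d/\alpha}$. Let $h=r^\alpha\leq t\wedge1$. It\^o's formula for $p_{h+t-s}(X_s-y)$ on $[t-h,t]$ and \eqref{e:2.1} give
\begin{equation}\label{e:3.1}
\bbE\,p_h(X_t-y)\leq n(t-h,2h)+Cr^{-1}\,\bbE\int_{t-h}^tp_h(X_s-y)\,|g(X_s)|\,\rd s .
\end{equation}
For a ball $B=B(z,r)$, let $\sigma_B:=t\wedge\inf\{s\geq t-h:X_s\in B\}$. By (i) at time $\sigma_B$ and Markov's inequality,
\[
\bbP(\sigma_B<t)\leq2\,\bbP(|X_t-z|\leq Cr)\leq Cr^d\,n(t,h).
\]
Using (i) again,
\[
\bbE\int_{t-h}^t(\id_B|g|)(X_s)\,\rd s\leq C\delta r\,\bbP(\sigma_B<t)\leq C\delta r^{d+1}n(t,h).
\]
Cover $\R^d$ by such balls with bounded overlap. Then $\sum_B\sup_Bp_h(\cdot-y)\leq Cr^{-d}$, and \eqref{e:3.1} becomes
\[
n(t,h)\leq n(t-h,2h)+C_1\delta\,n(t,h).
\]
Define $\kappa$ by $2^{-\kappa}=1-C_1\delta$. Then $n(t,h)\leq2^\kappa n(t-h,2h)$. We iterate this until the second argument lies between $(t_0\wedge1)/2$ and $t_0\wedge1$. The result is $n(t,h)\leq C_{t_0}h^{-\kappa}$ for all $t\geq t_0$ and $h\leq1$. Consequently
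\[
\|\partial_hP_hu\|_\infty\leq Ch^{-1}\|P_hu\|_\infty\leq C_{t_0,T}\,h^{-1-\kappa}.
\]
On the other hand, It\^o's formula for $p_h(X_s-y)$ on $[t_0,T]$ gives
\[
\|\partial_hP_hu\|_1\leq2+Ch^{-1/\alpha}\,\bbE|A|_T\leq C_T\,h^{-1+\beta/\alpha}.
\]
By interpolation, $\|\partial_hP_hu\|_{1/\theta}\leq C_{t_0,T}\,h^{-1+\theta\beta/\alpha-\kappa}$. We take $\delta$ so small that $\kappa<\theta\beta/\alpha$. Then this bound is integrable over $(0,1)$. Since $\|P_1u\|_{1/\theta}\leq CT$, assertion (ii) follows.
\end{proof}

We now fix $b=b^{(1)}+b^{(2)}$ with
\begin{equation}\label{e:3.2}
|b^{(1)}|\in\bbK_{d,\alpha-1},\qquad M_{b^{(1)}}(1)+\|b^{(2)}\|_{q,1}\leq\delta .
\end{equation}
Let $b_n:=b^{(1)}+b^{(2)}\id_{\{|b^{(2)}|\leq n\}}$, which is in the Kato class. For $f=(b_n-\varphi_\eps*b_n)\id_{B(0,n)}$ and $r<1$ we have $M_f(1)\leq2M_{b_n}(r)+r^{\beta-d}\|f\|_1$. So we can choose $\eps$, depending on $n$, such that $g_n:=\varphi_\eps*b_n$ satisfies
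\begin{equation}\label{e:3.3}
N\big((b_n-g_n)\id_{B(0,n)}\big)\leq1/n .
\end{equation}
The field $g_n$ is bounded, with bounded derivatives of all orders. Also $g_n\to b$ in $L^1_{\rm loc}$, $N(g_n)\leq\delta$, and $M_{g_n}(r)\leq\delta+Cnr^\beta$ for $r\leq1$.

The exponent conjugate to $1/\theta$ is $(q+1)/2$, and the norm of $b-b_n$ in $L^{(q+1)/2}(B(0,R))$ is at most $C_Rn^{-\theta}$. Hence Lemma \ref{L:3.4} and \eqref{e:3.3} give, for all $X\in\mathcal S$ and $n\geq R$,
\begin{equation}\label{e:3.4}
\bbE\int_{t_0}^T\big(|b-g_n|\,\id_{B(0,R)}\big)(X_t)\,\rd t\leq C_{t_0,T,R}\;n^{-\theta}.
\end{equation}

The SDE with drift $g_n$ has a unique strong solution, which belongs to $\mathcal S$. Let $T^n_t$ be its semigroup. For $f\in C_c^\infty(\R^d)$, differentiation of the flow shows that $T_t^nf$ has bounded spatial derivatives of all orders, locally uniformly in $t$, and that $\partial_tT_t^nf=\sL^{g_n}T_t^nf$. Let $\eta:=1-\beta\theta/2$, and write $[\,\cdot\,]_\eta$ for the H\"older seminorm of order $\eta$.

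\begin{lemma}\label{L:3.5}
For $f\in C_c^\infty(\R^d)$ and all $n\geq1$ and $t\geq0$,
\[
[T_t^nf]_\eta\leq C_f\qquad\text{and}\qquad\|\nabla T_t^nf\|_\infty\leq C_f\,n^{\theta/2}.
\]
\end{lemma}

\begin{proof}
Write $f_t:=T^n_tf$. Fix $T$, and let $H:=\sup_{t\leq T}[f_t]_\eta$ and $G:=\sup_{t\leq T}\|\nabla f_t\|_\infty$. Both are finite. For $h\leq t\wedge1$ and $t\leq T$ we have $f_t(x)=\bbE f_{t-h}(x+Y_h+A_h)$, where $A$ is the drift part of the solution started at $x$. Lemma \ref{L:3.4}(i) gives
\begin{equation}\label{e:3.5}
\|f_t-P_hf_{t-h}\|_\infty\leq H\,(C\delta h^{1/\alpha})^\eta .
\end{equation}
Let $h_j:=2^{-j}(t\wedge1)$ and $\psi_j:=P_{h_j}f_{t-h_j}$. Then $\psi_j\to f_t$ and $[\psi_0]_\eta\leq C_f$. Moreover
\[
\psi_{j+1}-\psi_j=P_{h_{j+1}}\big(f_{t-h_{j+1}}-P_{h_{j+1}}f_{t-h_j}\big).
\]
By \eqref{e:3.5}, this function is bounded by $C\delta^\eta Hh_j^{\eta/\alpha}$ and its gradient by $C\delta^\eta Hh_j^{(\eta-1)/\alpha}$. As $0<\eta<1$, summing over $j$ gives $H\leq C_f+C\delta^\eta H$. So $H\leq C_f$ for small $\delta$.

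Now let $r:=(\delta/n)^{1/\beta}$ and $h:=t\wedge r^\alpha$. By Duhamel's formula,
\[
\nabla f_t=\nabla P_hf_{t-h}+\int_0^h\nabla P_s\big(g_n\cdot\nabla f_{t-s}\big)\,\rd s .
\]
The first term is bounded by $\|\nabla f\|_\infty$ if $h=t$, and by $CHr^{\eta-1}$ otherwise. By \eqref{e:2.2}, the second is bounded by $CM_{g_n}(r)G\leq C\delta G$. For small $\delta$ we obtain $G\leq C_fr^{\eta-1}\leq C_fn^{\theta/2}$. None of the constants depends on $T$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T:1.2}.}
By \eqref{e:1.1}, after lowering $q$ slightly we may assume that $\|b^{(2)}\|_{q,r}\leq\delta/2$. Decreasing $r$, we also have $M_{b^{(1)}}(r)\leq\delta/2$. The process $r^{-1}X_{r^\alpha t}$ solves \eqref{e:1.2} with drift $r^\beta b(r\,\cdot)$. So we may assume \eqref{e:3.2}. Every weak solution of \eqref{e:1.2} then belongs to $\mathcal S$. Let $\tau_R$ denote the exit time from $B(0,R)$.

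\medskip

(i) \emph{Existence.} Fix $x$, and let $\omega_n$ be the supremum of $\bbE\int_0^\infty\e^{-t}|b-g_n|(X_t)\rd t$ over all $X\in\mathcal S$ started at $x$. Since $N(b-g_n)\leq2\delta$, Lemma \ref{L:3.4}(i) bounds three parts of this integral. The times $t\leq t_0\leq 1$ contribute at most $Ct_0^{1/\alpha}$. The times $t\geq T$ contribute at most $C\e^{-T}$. For $R>|x|$, the times in $[\tau_R\wedge T,T]$ contribute at most $C_T\bbP(\tau_R<T)\leq C_T/(R-|x|)$. The remaining part tends to $0$ by \eqref{e:3.4}. Hence $\omega_n\to0$.

Let $\mu_n$ be the resolvent measure of the solution with drift $g_n$ started at $x$. Then $\int|g_n-g_m|\,\rd\mu_n\leq\omega_n+\omega_m$. Lemma \ref{L:3.3}, with $h_m$ an a.e.\ convergent subsequence of $g_m$, gives a weak solution of \eqref{e:1.2} started at $x$.

\medskip

(ii) \emph{Uniqueness.} Let $X$ be any weak solution of \eqref{e:1.2}, with any initial law. Let $f\in C_c^\infty(\R^d)$ and $0<t_0<T\wedge1$. Apply It\^o's formula to $T^n_{T-t}f(X_t)$ between the times $t_0$ and $(\tau_R\vee t_0)\wedge T$. By Lemma \ref{L:3.5} and \eqref{e:3.4}, for $n\geq R$,
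\[
\big|\bbE f(X_T)-\bbE\,T^n_{T-t_0}f(X_{t_0})\big|\leq2\|f\|_\infty\,\bbP(\tau_R<T)+C_{f,t_0,T,R}\;n^{\theta/2}\,n^{-\theta}.
\]
Lemmas \ref{L:3.4}(i) and \ref{L:3.5} also give
\[
\bbE\big|T^n_{T-t_0}f(X_{t_0})-T^n_{T-t_0}f(X_0)\big|+\big\|T^n_Tf-T^n_{T-t_0}f\big\|_\infty\leq C_f\,t_0^{\eta/\alpha}.
\]
Letting $n\to\infty$, then $R\to\infty$ and $t_0\to0$, we find that
\begin{equation}\label{e:3.6}
\bbE f(X_T)=\lim_{n\to\infty}\bbE\,T_T^nf(X_0).
\end{equation}
By (i) and \eqref{e:3.6}, the limit $T_tf(x):=\lim_nT_t^nf(x)$ exists for every $x$. It is continuous in $x$ by Lemma \ref{L:3.5}. Now apply \eqref{e:3.6} to $X_{\sigma+\cdot}$ under $\bbP(\cdot\,|\,G)$, where $\sigma$ is a finite stopping time and $G\in\calF_\sigma$. This gives
\[
\bbE\big[f(X_{\sigma+t})\,\big|\,\calF_\sigma\big]=T_tf(X_\sigma).
\]
Thus every weak solution is a strong Markov process with the same transition function. Its law is therefore determined by its starting point. The remaining assertions follow from Lemma \ref{L:3.1}. \qed

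\section{Non-uniqueness}\label{S:4}

In this section $d\geq2$. We first show that solutions of the forward equation come from weak solutions of the SDE. This is a version of the superposition principle (see \cite{F}, and \cite{RXZ} for non-local operators), and the proof is the usual one by smoothing.

\begin{lemma}\label{L:4.1}
Let $b\in L^1(\R^d;\R^d)$, and let $u$ be a probability density with $|b|u\in L^1$ and
\begin{equation}\label{e:4.1}
u+\Lambda u+\dv(bu)=\delta_x
\end{equation}
in the sense of distributions. Then \eqref{e:1.2} has a weak solution started at $x$ whose resolvent measure has density $u$.
\end{lemma}

\begin{proof}
Let $v:=|b|u$, $R_1:=\int_0^\infty\e^{-t}P_t\,\rd t$ and $c_n:=(1+\|v\|_1/n)^{-1}$. Define
\[
u_n:=c_nP_{1/n}\big(u+n^{-1}R_1v\big),\qquad\pi_n:=c_nP_{1/n}\big(\delta_x+n^{-1}v\big),\qquad g_n:=\frac{c_nP_{1/n}(bu)}{u_n}.
\]
Then $u_n$ and $\pi_n$ are probability densities, and $u_n+\Lambda u_n+\dv(g_nu_n)=\pi_n$. By \eqref{e:2.1}, $P_{1/n}v\leq C_nu_n$. Together with the bounds on $\nabla^kp_t$, this shows that $g_n$ and all its derivatives are bounded.

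Let $X^n$ be the solution with drift $g_n$ and initial density $\pi_n$, and let $T_t^n$ be its semigroup. For $f\in C_c^\infty(\R^d)$ we test the equation for $u_n$ with $T_t^nf$ and get
\[
\frac{\rd}{\rd t}\Big(\e^{-t}\int u_n\,T_t^nf\Big)=-\e^{-t}\int\pi_n\,T_t^nf .
\]
Integrating over $t\in(0,\infty)$ shows that the resolvent measure of $X^n$ has density $u_n$. As $n\to\infty$, we have $\pi_n\to\delta_x$ weakly, while $u_n\to u$ and $g_nu_n\to bu$ in $L^1$. Hence $\int|g_n-h|u_n\to\int|b-h|u$ for every bounded continuous $h$. Choose $h_m\in C_c(\R^d;\R^d)$ converging to $b$ a.e.\ and in $L^1((1+u)\rd x)$, and apply Lemma \ref{L:3.3}.
\end{proof}

We measure errors in the Kantorovich--Rubinstein norm
\[
\|F\|_\KR:=\sup\big\{\langle F,\phi\rangle:\ \phi\in C_c^\infty(\R^d),\ |\nabla\phi|\leq1\big\}.
\]
Note that $\|\dv w\|_\KR\leq\|w\|_1$ and $\|\delta_y-\delta_z\|_\KR=|y-z|$. For $v\in C_c^\infty(\R^d)$ we have $\Lambda v=\dv\mathcal Jv$, where
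\[
\mathcal Jv(x):=c_{d,\alpha}\int_{\R^d}\big(v(x)-v(x+h)\big)\frac{h}{|h|^{d+\alpha}}\,\rd h
\]
for a suitable constant $c_{d,\alpha}>0$. Indeed, the symbol of $\dv\mathcal J$ is $c_{d,\alpha}\int(\xi\cdot h)\sin(\xi\cdot h)|h|^{-d-\alpha}\rd h$, a positive multiple of $|\xi|^\alpha$. Because $1<\alpha<2$,
\begin{equation}\label{e:4.2}
\int_{\R^d}(1\wedge|h|)\,|h|^{1-d-\alpha}\,\rd h<\infty ,
\end{equation}
and so $\mathcal Jv\in L^1$.

The next lemma is the building block of the construction. It shows that a small drift along a thin tube cancels a fixed fraction of a dipole.

\begin{lemma}\label{L:4.2}
For each $\delta\in(0,1]$ there is $\kappa\in(0,1)$ with the following property. Let $y\neq z$ and $L:=|y-z|$. Let $\Gamma_r$ be the $2r$-neighborhood of the segment $[y,z]$. For $r\in(0,1)$ there are a smooth divergence-free field $b_r$ and a smooth function $v_r\geq0$, both vanishing outside $\Gamma_r$, such that
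\[
|b_r|\leq C\delta r^{-\beta},\qquad\|v_r\|_1\leq Lr^\beta,\qquad\|b_rv_r\|_1\leq L,
\]
and
\begin{equation}\label{e:4.3}
\limsup_{r\to0}\big\|\delta_y-\delta_z-\Lambda v_r-\dv(b_rv_r)\big\|_\KR\leq(1-\kappa)L .
\end{equation}
\end{lemma}

\begin{proof}
Choose coordinates $x=(x_1,x')\in\R\times\R^{d-1}$ in which $y=0$ and $z=Le_1$. Let $\chi_r$ be smooth, equal to $1$ within distance $r$ of the segment and supported in $\Gamma_r$, with $0\leq\chi_r\leq1$ and $|\nabla\chi_r|\leq C/r$. Set
\[
b_r:=\delta r^{-\beta}\big(\partial_2(x_2\chi_r)\,e_1-\partial_1(x_2\chi_r)\,e_2\big).
\]
This field is divergence-free, is bounded by $C\delta r^{-\beta}$, and equals $\delta r^{-\beta}e_1$ within distance $r$ of the segment.

Fix a smooth probability density $\psi$ supported in the unit ball of $\R^{d-1}$. Regard it as a function on $\R^d$ that does not depend on $x_1$, and let $\Xi:=\mathcal J\psi$. Then $\Xi$ depends only on $x'$, and $\Xi\in L^1(\R^{d-1})$ by \eqref{e:4.2}. By symmetry in $h_1$, we have $\Xi\perp e_1$. Put
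\[
C_0:=1+\|\Xi\|_{L^1(\R^{d-1})},\qquad\Psi:=\frac{\psi+|\Xi|}{C_0},\qquad a:=\frac{\delta}{2C_0^2}.
\]
Then $\Psi$ is a probability density on $\R^{d-1}$. We write $\psi_r(x'):=r^{1-d}\psi(x'/r)$, and define $\Xi_r$ and $\Psi_r$ in the same way. Take $\xi\in C_c^\infty((0,L))$ with $0\leq\xi\leq1$ and $\int\xi\geq L/2$, and set
\[
v_r(x):=a\,r^\beta\,\xi(x_1)\,\psi_r(x').
\]
Then $b_rv_r=\delta a\,\xi\,\psi_r\,e_1$, and the bounds on $\|v_r\|_1$ and $\|b_rv_r\|_1$ follow.

By scaling, $\mathcal J(r^\beta\psi_r)=\Xi_r$. Therefore
\[
\mathcal Jv_r(x)-a\,\xi(x_1)\Xi_r(x')=c_{d,\alpha}\,a\,r^\beta\int\big(\xi(x_1)-\xi(x_1+h_1)\big)\psi_r(x'+h')\frac{h}{|h|^{d+\alpha}}\,\rd h .
\]
By \eqref{e:4.2}, the $L^1$ norm of this difference is $O(r^\beta)$. Next let $W_r(x):=\id_{(0,L)}(x_1)\Psi_r(x')e_1$. Its divergence is the average of the translates of $\delta_y-\delta_z$ by $(0,x')$ with respect to $\Psi_r$. Hence
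\[
\|\delta_y-\delta_z-\dv W_r\|_\KR\leq2\int(|x'|\wedge L)\,\Psi_r(x')\,\rd x'\longrightarrow0 .
\]
Since $\Xi\perp e_1$, the left side of \eqref{e:4.3} is thus at most
\begin{equation}\label{e:4.4}
\big\|W_r-b_rv_r-a\,\xi\,\Xi_r\big\|_1=\int_0^L\!\!\int_{\R^{d-1}}\Big[(\Psi-\delta a\xi\psi)^2+a^2\xi^2|\Xi|^2\Big]^{1/2}\rd x'\,\rd x_1 ,
\end{equation}
which does not depend on $r$. We have $\Psi-\delta a\xi\psi\geq\Psi/2$ and $|\Xi|\leq C_0\Psi$. By the inequality $\sqrt{s^2+t^2}\leq s+t^2/(2s)$, the integrand is at most $\Psi-\delta a\xi\psi+C_0a^2\xi|\Xi|$. So \eqref{e:4.4} is at most
\[
L-(\delta a-C_0^2a^2)\int\xi\ \leq\ \Big(1-\frac{\delta^2}{8C_0^2}\Big)L .
\]
This proves the lemma with $\kappa=\delta^2/(8C_0^2)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T:1.4}.} Fix $\delta\in(0,1]$, and let $\kappa$ be as in Lemma \ref{L:4.2}. We proceed in four steps.

\medskip

(i) \emph{The drift.} List the ordered pairs of distinct rational points as $(y_j,z_j)$, $j\geq1$, so that each pair occurs infinitely often. Let $L_j:=|y_j-z_j|$. We choose radii $r_j\leq r_{j-1}/2$ inductively, starting from $r_0=1$. Write $b_j$, $v_j$, $\Gamma_j$ for the objects that Lemma \ref{L:4.2} gives for the $j$-th pair and the radius $r_j$. As $r_j\to0$ we have $\|v_j\|_1\to0$. Also $\|b_j\|_1=O(r_j^{d-1-\beta})\to0$, because $d\geq2$. The functions chosen earlier are bounded. So we can arrange that
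\begin{gather*}
\|b_j\|_1+\int(1+|y|)v_j(y)\,\rd y+\sum_{i<j}\big(\|b_iv_j\|_1+\|b_jv_i\|_1\big)\leq2^{-j},\\
\big\|\delta_{y_j}-\delta_{z_j}-\Lambda v_j-\dv(b_jv_j)\big\|_\KR\leq(1-\kappa)L_j+2^{-j}.
\end{gather*}
Let $b:=\sum_jb_j$. The series converges absolutely in $L^1$, the field $b$ is divergence-free, and
\begin{equation}\label{e:4.5}
\|(b-b_j)v_j\|_1\leq2^{1-j}.
\end{equation}

\medskip

(ii) \emph{Its norm.} The radii decrease geometrically. So, up to a null set, $\{|b|>t\}$ is contained in the union of those $\Gamma_j$ for which $C\delta r_j^{-\beta}>t$. For every ball of radius $\rho$ we have $|\Gamma_j\cap B(x,\rho)|\leq C\rho\,r_j^{d-1}$. Summing a geometric series,
\[
\big|\{|b|>t\}\cap B(x,\rho)\big|\leq C\rho\,(\delta/t)^{q_*}.
\]
Since $d-q_*\beta=1$, this says that $\|b\|^*_{q_*,\infty}\leq C\delta$. We take $\delta$ with $C\delta\leq\eps$.

\medskip

(iii) \emph{Approximate solvability.} Fix $x\in\R^d$. For $v$ with $(1+|b|)v\in L^1$, define
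\[
\mathcal Mv:=v-\Big(\int v\Big)\delta_x+\Lambda v+\dv(bv).
\]
By step (i),
\begin{equation}\label{e:4.6}
\|\delta_{y_j}-\delta_{z_j}-\mathcal Mv_j\|_\KR\leq(1-\kappa)L_j+(4+|x|)2^{-j},\qquad\|bv_j\|_1\leq L_j+2^{1-j}.
\end{equation}
Let $\mathcal X$ be the space of distributions that are $\|\cdot\|_\KR$-limits of finite sums $\sum_im_i(\delta_{y^i}-\delta_{z^i})$. It contains all compactly supported signed measures of total mass zero. By density of $C_c^\infty$ in $L^1$, it contains $\dv w$ for every $w\in L^1$. Hence $\mathcal Mv\in\mathcal X$ for $v\in C_c^\infty(\R^d)$.

We claim that for every $F\in\mathcal X$ and $\eps'>0$ there is a nonnegative $v\in C_c^\infty(\R^d)$ with
\begin{equation}\label{e:4.7}
\|v\|_1\leq\eps',\qquad\|bv\|_1\leq2\|F\|_\KR,\qquad\|F-\mathcal Mv\|_\KR\leq(1-\kappa/2)\|F\|_\KR .
\end{equation}
We may assume $F\neq0$. By Kantorovich--Rubinstein duality, the norm of a finitely supported measure of mass zero is the minimum of $\sum_im_i|y^i-z^i|$ over its representations as a sum of the above form with $m_i>0$. So $F$ can be approximated arbitrarily well by such a sum in which the points are rational and $\sum_im_i|y^i-z^i|$ is arbitrarily close to $\|F\|_\KR$. For each $i$ choose a large index $j_i$ with $(y_{j_i},z_{j_i})=(y^i,z^i)$. By \eqref{e:4.6}, the function $v=\sum_im_iv_{j_i}$ satisfies \eqref{e:4.7}.

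\medskip

(iv) \emph{Iteration.} Let $u_0\in C_c^\infty(\R^d)$ be a probability density and let $\eps'>0$. Put $F_0:=-\mathcal Mu_0$. Given $F_k\in\mathcal X$, let $v^{(k)}$ be given by \eqref{e:4.7} for $F_k$, with $2^{-k-2}\eps'$ in place of $\eps'$. Set $F_{k+1}:=F_k-\mathcal Mv^{(k)}$. Then $\|F_k\|_\KR\leq(1-\kappa/2)^k\|F_0\|_\KR$. So $v:=\sum_kv^{(k)}$ is nonnegative, the series converges in $L^1((1+|b|)\rd x)$, $\|v\|_1\leq\eps'/2$, and $\mathcal Mv=F_0$ in the sense of distributions. The probability density
\[
u:=\frac{u_0+v}{1+\|v\|_1}
\]
satisfies $|b|u\in L^1$, $\|u-u_0\|_1\leq\eps'$ and $\mathcal Mu=0$. The last identity is \eqref{e:4.1}. By Lemma \ref{L:4.1}, $u$ is the density of the resolvent measure of a weak solution started at $x$. The densities $u_0$ are dense among all probability densities, and $b$ depends on neither $x$ nor $u_0$. Together with Lemma \ref{L:3.1}, this proves the theorem. \qed

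\end{document}
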